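\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{On the linearity of Mostow--Siu groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mostow and Siu constructed compact K\"ahler surfaces of negative curvature
which are not covered by the ball. We prove that infinitely many of these
surfaces have fundamental groups which are linear over $\Z$, and hence
residually finite. The groups embed as discrete and undistorted subgroups of
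$U(3,3)$. The embedding is a representation of the affine Hecke algebra of
$GL_3$ at a root of unity, and its faithfulness is proved by Hodge theory.
\end{abstract}

\section{Introduction and statements}

The first compact K\"ahler surfaces of negative sectional curvature which are
not ball quotients were found by Mostow and Siu in \cite{MS}. They start from
a subgroup of $PU(2,1)$ generated by three complex reflections, which in
general is not discrete, and make it act properly on a complex surface
branched over the ball. Other examples are due to Zheng, Deraux, and Stover
and Toledo (see \cite{Zh,Der1,Der2,ST}).

We consider the question whether the fundamental groups of the Mostow--Siu
surfaces are linear, or at least residually finite. These groups are word
hyperbolic. However, hyperbolic groups need not be linear (\cite{Ka}), and an
example which is not residually finite was recently announced in \cite{OA}.
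The construction provides a homomorphism into $PU(2,1)$, but does not
determine its kernel. We have not found in the literature any Mostow--Siu
surface whose group is shown to be residually finite.

\vspace{0.2cm}\noindent
The surfaces depend on the order $p\in\{3,4,5\}$ of the reflections and on an
integer $m$. Throughout the paper we put
\[ \kappa=\frac12-\frac1p. \]
For $m>1/\kappa$, write $\kappa-\frac1m=\frac kn$ in lowest terms. In
Section \ref{orb} we recall the definition of a compact orbifold $X(p;m,n)$.
It is a ball quotient when $k=1$. When $k\geq2$, its smooth finite covers are
the \emph{Mostow--Siu surfaces of type $(p,m)$}, and $k$ is their order of
branching over the ball. Our first result is:

\begin{theorem}\label{main}
Let $M$ be a Mostow--Siu surface of type $(p,m)$, where one of the following
holds:
\begin{enumerate}
\item $p=3$ and $m\equiv 0$ or $12 \pmod{36}$;
\item $p=4$ and $m\equiv 0 \pmod{8}$;
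\item $p=5$ and $m\equiv 0,40,60$ or $80 \pmod{100}$.
\end{enumerate}
Then $\pi_1(M)$ has a faithful representation into $GL(6,\Z[e^{2\pi i/m}])$,
whose image is a discrete and quasi-isometrically embedded subgroup of
$U(3,3)$. In particular, $\pi_1(M)$ is linear over $\Z$ and residually finite.
\end{theorem}

\noindent
These surfaces fall into infinitely many commensurability classes, and every
odd branching order $k\geq3$ occurs among them. The congruences say exactly
that $n=m$. We do not settle the question for the surfaces with $n\neq m$
(see Remark \ref{limit}).

\vspace{0.2cm}\noindent
Theorem \ref{main} follows from the determination of the kernel of a braid
group representation. Let $B$ be the group of braids on three strands in
$\C^*$. It is generated by two half-twists $\sigma_1,\sigma_2$ and a loop
$Y_1$ of the first strand around the origin. We set $Y_2=\sigma_1Y_1\sigma_1$
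and $Y_3=\sigma_2Y_2\sigma_2$. In Section \ref{hecke} we define a principal
series representation $\rho$ of $B$, of dimension six, which depends on $p$
and $n$.

\begin{theorem}\label{pres}
Let $p\in\{3,4,5\}$, and let $n$ be an integer such that $\ell=\kappa n$ is an
integer greater than $2$. Then $\rho(B)\subset GL(6,\Z[e^{2\pi i/n}])$ is the
orbifold fundamental group of $X(p;n,n)$. Explicitly, it is presented by the
generators $\sigma_1,\sigma_2,Y_1$ and the relations:
\[
\begin{array}{ll}
\mbox{\rm Braid relations:} &
\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2,\quad
Y_1\sigma_2=\sigma_2Y_1,\quad (Y_1\sigma_1)^2=(\sigma_1Y_1)^2,\\
\mbox{\rm Power relations:} & \sigma_1^p=Y_1^n=Y_3^n=1,\\
\mbox{\rm Center relation:} & Y_1Y_2Y_3=1.
\end{array}
\]
Moreover, it is a discrete and quasi-isometrically embedded subgroup of
$U(3,3)$.
\end{theorem}

\noindent
The proof is geometric. The representation $\rho$ is rigid, so by a theorem of
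Simpson (\cite{Si}) it underlies a complex variation of Hodge structure. Along
each of the two boundary curves of the orbifold this variation splits into
three variations of rank two over a triangle orbifold, and these can be
determined completely. We deduce that the Hodge numbers are $(1,2,2,1)$ and
that the Kodaira--Spencer map is invertible along the boundary. The complement
of the boundary is affine, so this map is invertible everywhere. A gradient
estimate then shows that one matrix coefficient of $\rho$ grows exponentially
with the word length.

\vspace{0.2cm}\noindent
The closest earlier work is that of Filip (\cite{Fi}). He considers variations
of type $(1,1,1,1)$ over a Riemann surface, and derives growth of the
monodromy from the invertibility of a second fundamental form, by estimating
gradients of Hodge norms of flat vectors. Section \ref{growth} adapts this
idea to other Hodge numbers and to a base of higher dimension. It is also akin
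to the fact that complete spacelike surfaces in the pseudo-hyperbolic space
$\mathbb H^{2,r}$ are entire graphs (see \cite{CTT}). Principal series
representations are familiar as monodromy representations of the
hypergeometric systems of Heckman and Opdam (\cite{HO}), but these
differential equations will not be needed.

\section{Orbifolds and Hecke algebra representations}

\subsection{The orbifolds of Mostow and Siu}\label{orb}
We begin with a description of the orbifolds and their fundamental groups.

Let $T=(\C^*)^3/\C^*\subset\C P^2$, and let $S$ be the blow-up of $\C P^2$ at
the three coordinate points. The complement of $T$ in $S$ is a hexagon of
$(-1)$-curves. Three of them are the strict transforms $E_i$ of the lines
$z_i=0$. The other three are the exceptional curves $F_i$, along which $z_i$
dominates the other two coordinates. The group $W=S_3$ acts on $S$ by
permuting the coordinates. The three curves $z_i=z_j$, called the
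\emph{mirrors}, pass through the point $o=(1:1:1)$. We write $\overline E$
and $\overline F$ for the images of $E_1$ and $F_3$ in $S/W$. They meet in one
point, which we call the \emph{corner}.

\begin{definition}
The orbifold $X(p;m,n)$ has underlying space $S/W$. It has ramification order
$p$ along the image of the mirrors, $m$ along $\overline E$ and $n$ along
$\overline F$.
\end{definition}

Near $o$ the image of the mirrors is an ordinary cusp. The chart there is the
quotient map of $\C^2$ by the complex reflection group
\[ G_p=\langle\sigma_1,\sigma_2\mid
\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2,\ \sigma_1^p=1\rangle, \]
which has order $24$, $96$ or $600$ (see \cite{Cox,OS}). At the other points
the charts are obtained by extracting roots of local coordinates on $S$ or on
$S/W$.

\begin{remark}
The surface $S$ is the Deligne--Mostow compactification (\cite{DM}) of the
space of five points $z_1,z_2,z_3,0,\infty$ on the sphere, with weights
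$\kappa,\kappa,\kappa,1-\kappa-\frac1m,1-2\kappa+\frac1m$. The associated
complex hyperbolic metric has cone angle $2\pi/m$ along the $E_i$ and
$2\pi k/n$ along the $F_i$. This is the description of the Mostow--Siu
construction which we use; compare \cite{Der1}.
\end{remark}

The group $B$ is presented by the braid relations of Theorem \ref{pres}.
Choose a base configuration with $0<z_1\ll z_2\ll z_3$. Then $Y_i$ is the loop
along which $z_i$ turns once counterclockwise around the origin. The $Y_i$
commute with each other, $\sigma_1$ commutes with $Y_3$, and $Y_1Y_2Y_3$ is an
orbit of the circle action by homotheties. Thus $B/\langle Y_1Y_2Y_3\rangle$
is the orbifold fundamental group of the quotient by $W$ of the complement of
the mirrors in $T$.

At the corner we have the coordinates $z_1/z_2$ and $z_2/z_3$. The meridians
of $\overline E$ and $\overline F$ are therefore $Y_1$ and $Y_3^{-1}$, and
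\begin{equation}\label{pi1}
\pi_1^{\rm orb}X(p;m,n)=
B/\langle\!\langle\, \sigma_1^p,\ Y_1^m,\ Y_3^n,\ Y_1Y_2Y_3\,\rangle\!\rangle.
\end{equation}

\vspace{0.2cm}\noindent
From now on $p$, $n$ and $\ell$ are as in Theorem \ref{pres}. We put
$X=X(p;n,n)$ and $\Gamma=\pi_1^{\rm orb}X$. Notice that $n$ is even and that
\begin{equation}\label{range}
3\leq\ell\leq 3n/10.
\end{equation}

Apart from the mirrors, the points of $S$ with nontrivial stabilizer in $W$
are the two points $(1:\omega:\omega^2)$, where $\omega$ is a primitive cube
root of unity, and the points $z_j=-z_k$ on $E_i$ and $F_i$, where
$\{i,j,k\}=\{1,2,3\}$. Consequently every local group of $X$ is contained in
one of the following, whose generators are indicated up to conjugacy:
\begin{enumerate}
\item at $o$, the group $G_p$, generated by $\sigma_1,\sigma_2$;
\item at the corner, $(\Z/n\Z)^2$, generated by $Y_1,Y_3$;
\item where the mirrors meet $\overline E$ and $\overline F$, the group
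$\Z/p\Z\times\Z/n\Z$, generated by $\sigma_2,Y_1$ and by $\sigma_1,Y_3$
respectively;
\item at the points $z_j=-z_k$ of $\overline E$ and $\overline F$, a cyclic
group of order $2n$, generated by a square root of $Y_1$ and of $Y_3$
respectively;
\item at $(1:\omega:\omega^2)$, a cyclic group of order $3$, generated by the
rotation of an equilateral configuration through one third of a turn. This
element conjugates one of $\sigma_1,\sigma_2$ to the other.
\end{enumerate}
For the fourth item, observe that the transposition $(23)$ changes the signs
of both coordinates $(z_2+z_3)/(z_2-z_3)$ and $z_1/(z_2-z_3)$.

\subsection{A principal series representation at a root of unity}\label{hecke}
In this section we define $\rho$ and prove that it is irreducible, rigid, and
self-dual up to a character. Set
\[ \xi=e^{2\pi i/n},\qquad q=\xi^{\ell}=-e^{-2\pi i/p}. \]

The affine Hecke algebra $\mathcal H$ is the quotient of $\C B$ by the
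relations $(\sigma_i-1)(\sigma_i+q)=0$. Its commuting elements
\[ Z_1=qY_1,\qquad Z_2=Y_2,\qquad Z_3=q^{-1}Y_3 \]
satisfy $\sigma_iZ_i\sigma_i=qZ_{i+1}$, or equivalently
\begin{equation}\label{bern}
\sigma_iZ_i=Z_{i+1}\bigl(\sigma_i-(1-q)\bigr).
\end{equation}
By Bernstein's basis theorem (see \cite{Lu}), $\mathcal H$ is the tensor
product, as a vector space, of the six-dimensional Hecke algebra generated by
$\sigma_1,\sigma_2$ and the algebra $\mathcal A$ of Laurent polynomials in the
$Z_i$. The same holds over $\Z[\xi]$.

\begin{definition}
Let $\chi$ be the character of $\mathcal A$ which sends $(Z_1,Z_2,Z_3)$ to
$(\xi^{-1},1,\xi)$. We denote by $\rho$ the representation of $B$ on
$V=\mathcal H\otimes_{\mathcal A}\C_\chi$.
\end{definition}

Thus $V$ is free of rank one over the finite Hecke algebra, and $\rho$ takes
values in $GL(6,\Z[\xi])$. By (\ref{bern}), $\mathcal A$ acts triangularly in
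the standard basis, and its characters are the six permutations of $\chi$.
These are distinct. Hence $V$ has a basis $e_w$, indexed by the orderings
$w=(w_1,w_2,w_3)$ of $\{-1,0,1\}$, such that
\[ Z_ie_w=\xi^{w_i}e_w. \]
The $\sigma_i$ are diagonalizable, with eigenvalues $1$ and $e^{-2\pi i/p}$.
It follows from (\ref{pi1}) that $\rho$ factors through $\Gamma$.

We write $s_iw$ for the ordering obtained by exchanging $w_i$ and $w_{i+1}$.

\begin{lemma}\label{block}
We have $\sigma_ie_w=a\,e_w+b\,e_{s_iw}$, with $|a|>1$ and $b\neq0$.
\end{lemma}
\begin{proof}
The plane spanned by $e_w$ and $e_{s_iw}$ is an eigenspace of $Y_3$ when
$i=1$, and of $Y_1$ when $i=2$. It is therefore invariant under $\sigma_i$.
Comparing diagonal entries in (\ref{bern}) gives
\[ a=\frac{1-q}{1-\xi^{w_i-w_{i+1}}},\qquad
|a|=\frac{\sin(\pi\ell/n)}{\sin(\pi d/n)}, \]
where $d=|w_i-w_{i+1}|\leq 2$. By (\ref{range}) we have $|a|>1$. As the
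eigenvalues of $\sigma_i$ have modulus one, $e_w$ is not an eigenvector.
\end{proof}

\begin{proposition}\label{rigid}
\begin{enumerate}
\item The representation $\rho$ is irreducible.
\item Every representation $\Gamma\to GL(V)$ close enough to $\rho$ is
conjugate to $\rho$.
\item There is a character $\varepsilon$ of $\Gamma$, of finite order, such
that $V\cong V^*\otimes\varepsilon$.
\end{enumerate}
\end{proposition}
\begin{proof}
A nonzero submodule contains some $e_w$, and then all of them by
Lemma \ref{block}. This proves the first claim. It implies that any
six-dimensional $\mathcal H$-module which contains an eigenvector of
$\mathcal A$ with character $\chi$ is isomorphic to $V$, since it receives a
nonzero map from $V$.

The subgroups $\langle\sigma_1\rangle$ and $\langle Y_1,Y_2,Y_3\rangle$ of
$\Gamma$ are finite. A representation close to $\rho$ thus has the same
restrictions to them, up to isomorphism. It is then an $\mathcal H$-module in
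which $\chi$ occurs, and the second claim follows.

Finally, define $\varepsilon(\sigma_i)=-q$ and $\varepsilon(Y_1)=q^{-2}$. Then
$\varepsilon(Y_2)=1$ and $\varepsilon(Y_3)=q^2$, so that $\varepsilon$ is a
character of $\Gamma$. On $V^*\otimes\varepsilon$ the $\sigma_i$ are again
diagonalizable with eigenvalues $1$ and $-q$, and $Z_i$ acts on the dual basis
vector $e_w^*$ by $\xi^{-w_i}$. Hence $\chi$ occurs in this module as well.
\end{proof}

\begin{lemma}\label{local}
The representation $\rho$ is injective on every local group of $X$.
\end{lemma}
\begin{proof}
We go through the list of Section \ref{orb}.

The restriction of $V$ to $\langle\sigma_1,\sigma_2\rangle$ is the regular
representation of the finite Hecke algebra. Its kernel is thus contained in
that of the reduced Burau representation with eigenvalues $1$ and
$e^{-2\pi i/p}$. The latter is the reflection representation of $G_p$, which
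is faithful (\cite{Cox}; see also \cite[Proposition 3.1]{FK}).

If $Y_1^aY_3^b$ acts trivially, then $aw_1+bw_3$ is independent of $w$ modulo
$n$. Taking $(w_1,w_3)=(1,0)$, $(1,-1)$ and $(0,-1)$, we get
$a\equiv b\equiv0 \pmod n$.

By Lemma \ref{block}, both eigenvalues of $\sigma_2$ occur on each eigenspace
of $Y_1$. So if $\sigma_2^aY_1^b$ acts trivially, then $p$ divides $a$, and
then $n$ divides $b$. The same applies to $\sigma_1$ and $Y_3$.

In the fourth case the square of the image of the generator has even order
$n$, so this image has order $2n$. In the last case the generator acts
nontrivially because $\rho(\sigma_1)\neq\rho(\sigma_2)$.
\end{proof}

By Selberg's lemma, $\rho(\Gamma)$ has a torsion-free normal subgroup of
finite index. Let $\Gamma_0$ be its preimage in $\Gamma$. Lemma \ref{local}
shows that the corresponding cover $M_0$ of $X$ is a smooth compact surface.
It is finite over $S/W$, and hence projective. We denote its universal cover
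by $\tX$. The action of $\Gamma$ on $\tX$ is faithful, proper and cocompact.

\subsection{The Hodge structure}\label{hodge}
We now equip $\rho$ with a variation of Hodge structure. It is convenient to
index the Hodge bundles so that the Higgs field raises the index.

\begin{definition}
A \emph{variation} on a complex manifold is a flat complex vector bundle, with
a flat Hermitian form $Q$ and a smooth $Q$-orthogonal decomposition
$\bigoplus_jV^j$, such that:
\begin{enumerate}
\item the form $(-1)^jQ$ is positive definite on $V^j$. These forms define the
\emph{Hodge metric} $\langle\ ,\ \rangle$;
\item the flat connection is $\nabla+\theta+\theta^*$, where $\nabla$
preserves the decomposition and the Hodge metric, $\theta$ is a $(1,0)$-form
with values in $\bigoplus_j{\rm Hom}(V^j,V^{j+1})$, and $\theta^*$ is its
adjoint for the Hodge metric.
\end{enumerate}
We call $j$ the \emph{level}, and $\theta$ the \emph{Higgs field}.
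\end{definition}

This is a polarized complex variation of Hodge structure in the sense of
\cite{Si}. The operator $\nabla^{0,1}$ makes the $V^j$ holomorphic bundles,
and $\theta$ is holomorphic. All levels may be shifted by the same integer,
provided that the sign of $Q$ is adjusted. We will use the following results,
in which the base is a smooth connected projective variety.
\begin{enumerate}
\item[(H1)] An irreducible local system which has no nontrivial small
deformation underlies a variation (\cite[Lemma 4.5]{Si}).
\item[(H2)] The Hodge decomposition of a variation on an irreducible local
system is unique up to a shift of the levels (\cite[1.13]{De}).
\item[(H3)] If the local system is trivial, then the Hodge decomposition is
constant. This is the theorem of the fixed part (\cite{Gr}, \cite[1.11]{De}).
\item[(H4)] If $P\oplus P'$ is a variation of rank two on a curve, and its
Higgs field from $P$ to $P'$ is not identically zero, then
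$\deg P=-\deg P'>0$. This follows from the curvature formula for Hodge
bundles (\cite{Gr}).
\end{enumerate}

\begin{proposition}\label{vhs}
The trivial flat bundle $\tX\times V$ carries a variation for which $Q$ is
invariant under $\rho$, and $V^j(\gamma x)=\rho(\gamma)V^j(x)$ for all
$\gamma\in\Gamma$. Up to a shift of the levels and a constant factor in the
Hodge metric, this variation is isomorphic to its dual.
\end{proposition}
\begin{proof}
By a construction of Serre (\cite{Se}), the finite group $\Gamma/\Gamma_0$
acts freely on some simply connected smooth projective variety $R$. Then
$(\tX\times R)/\Gamma$ is a smooth projective variety with fundamental group
$\Gamma$. Proposition \ref{rigid} and (H1) give a variation on it with
monodromy $\rho$. By (H3), the lift of this variation to $\tX\times R$ is
constant along $R$. It therefore comes from an equivariant variation on $\tX$.

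As $\varepsilon$ is unitary, the dual variation defines a variation on the
local system $V^*\otimes\varepsilon\cong V$. By (H2) the two Hodge
decompositions agree up to a shift. The two flat Hermitian forms are
proportional by Schur's lemma.
\end{proof}

\section{The image of the principal series representation}

\subsection{Triangle groups along the boundary curves}\label{triangle}
Here we compute the variation along the curves lying over $\overline E$ and
$\overline F$, and read off its Hodge numbers.

Our choice of base configuration determines a point $x_0\in\tX$ over the
corner, with stabilizer $\langle Y_1,Y_3\rangle$. Let $D$ and $D'$ be the
components through $x_0$ of the preimages of $\overline E$ and $\overline F$.
They meet transversally at $x_0$. The element $Y_1$ fixes $D$ pointwise and
acts by $\xi$ on $T_{x_0}D'$. Likewise, $Y_3^{-1}$ fixes $D'$ pointwise and
acts by $\xi$ on $T_{x_0}D$.

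The subspaces $V^j(x_0)$ are invariant under $Y_1$ and $Y_3$, so each $e_w$
lies in one of them. We denote its level by $h(w)$. The vectors $e_w$ are
pairwise $Q$-orthogonal, because they belong to distinct unitary characters.

The preimage of $\overline E$ in $\tX$ is a disjoint union of smooth curves.
The stabilizer $\Gamma_D$ of $D$ is the image of the fundamental group of the
region $|z_1|\ll|z_2|,|z_3|$. Thus it is generated by $\sigma_2$ and the
$Y_i$, and it centralizes $Y_1$. Let $C\subset M_0$ be the image of $D$, and
let $N$ be the degree of the Galois cover $C\to\overline E\cong\C P^1$. This
cover is ramified over three points: the point $z_2=-z_3$, the point on the
mirror, and the corner. The ramification indices are $2$, $p$ and $n$
respectively, and so
\begin{equation}\label{canon}
\deg K_C=N\Bigl(1-\frac12-\frac1p-\frac1n\Bigr)=\frac{N(\ell-1)}{n}.
\end{equation}

For $c\in\{-1,0,1\}$ let $U_c\subset V$ be the plane spanned by the two
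vectors $e_w$ with $w_1=c$. These planes are the eigenspaces of $Y_1$. Since
$Y_1$ preserves the Hodge decomposition at every point of $D$, each $U_c$
defines a $\Gamma_D$-equivariant variation of rank two on $D$, and hence a
variation on $C$.

\begin{lemma}\label{ranktwo}
Suppose that $w_2<w_3$, and put $d=w_3-w_2$. Then $h(s_2w)=h(w)+1$. Write
$U_{w_1}=P\oplus P'$ along $D$, where $P$ has level $h(w)$. The Higgs field
$\varphi:TD\otimes P\to P'$ vanishes to order exactly $d-1$ at the points over
the corner, and has no other zeros. On $C$ we have
\[ \deg P=\frac{N(\ell-d)}{2n}. \]
\end{lemma}
\begin{proof}
Since $\sigma_2$ preserves $Q$, Lemma \ref{block} gives
\[ (1-|a|^2)\,Q(e_w,e_w)=|b|^2\,Q(e_{s_2w},e_{s_2w}). \]
Thus $Q$ has opposite signs on these two vectors, and their levels are
different. Along $D$ the plane $U_{w_1}$ is then the sum of two Hodge line
bundles. For the moment let $P$ denote the one of smaller level, and $P'$ the
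other one. If the Higgs field were identically zero, then $P$ would be a
constant line invariant under $\Gamma_D$. This contradicts Lemma \ref{block}.
So the two levels are consecutive and $\varphi\not\equiv0$.

By (H4), the number of zeros of $\varphi$ on $C$ is
\begin{equation}\label{zeros}
\deg K_C-2\deg P<\frac{N(\ell-1)}{n}.
\end{equation}
The order of vanishing is constant on each fiber of $C\to\overline E$. Hence,
if $\varphi$ vanishes to order $r\geq0$ at a point $x$ of ramification index
$t$, then
\begin{equation}\label{bound}
\frac rt<\frac{\ell-1}{n}<\kappa.
\end{equation}
Furthermore, the leading Taylor coefficient of $\varphi$ at $x$ is an
isomorphism
\begin{equation}\label{taylor}
(T_xD)^{\otimes(r+1)}\otimes P_x\longrightarrow P'_x,
\end{equation}
which commutes with the stabilizer of $x$.

When $t\leq2$, the inequality (\ref{bound}) forces $r=0$.

Over the point on the mirror, a conjugate of $\sigma_2$ acts on $T_xD$ by
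$e^{2\pi i/p}$, and the ratio of its eigenvalues on $U_{w_1}$ is
$e^{\pm2\pi i/p}$. By (\ref{taylor}) we have $r+1\equiv\pm1\pmod p$, so that
either $r=0$ or $r\geq p-2$. The second possibility would give
$r/p\geq2\kappa$, contrary to (\ref{bound}).

Now take $x=x_0$. The element $Y_3^{-1}$ acts by $\xi$ on $T_{x_0}D$, by
$q^{-1}\xi^{-w_3}$ on $e_w$, and by $q^{-1}\xi^{-w_2}$ on $e_{s_2w}$. By
(\ref{taylor}), we have $r+1\equiv d\pmod n$ if $P_{x_0}=\C e_w$, and
$r+1\equiv-d\pmod n$ otherwise. But (\ref{bound}) gives $r+1<\ell$, and
$\ell+d<n$ by (\ref{range}). Therefore $P_{x_0}=\C e_w$ and $r=d-1$.

The total number of zeros is thus $N(d-1)/n$. The value of $\deg P$ follows
from (\ref{canon}) and the left hand side of (\ref{zeros}).
\end{proof}

The same proof works on $D'$. There one uses the eigenspaces of $Y_3$, the
half-twist $\sigma_1$, and the element $Y_1$, which acts by $\xi$ on
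$T_{x_0}D'$ and by $q^{-1}\xi^{w_1}$ on $e_w$. The conclusion is that
$h(s_1w)=h(w)+1$ whenever $w_1<w_2$, and that the other assertions of
Lemma \ref{ranktwo} hold on $D'$ with $d=w_2-w_1$.

Hence, after a shift, $h(w)$ is the number of inversions of $w$. We fix this
normalization. The spaces $V^j(x_0)$ are spanned by the following vectors:
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
V^0&V^1&V^2&V^3\\ \hline
e_{(-1,0,1)}&e_{(-1,1,0)},\ e_{(0,-1,1)}&
e_{(0,1,-1)},\ e_{(1,-1,0)}&e_{(1,0,-1)}
\end{array}
\end{equation}
In particular, the Hodge numbers are $(1,2,2,1)$ and $Q$ has signature
$(3,3)$.

\subsection{The Kodaira--Spencer map}
The first component of the Higgs field is a map between two bundles of rank
two. We use the preceding computation to show that it never degenerates.

\begin{proposition}\label{KS}
The map $\theta:T\tX\otimes V^0\to V^1$ is an isomorphism at every point of
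$\tX$.
\end{proposition}
\begin{proof}
We first work along $D$. The action of $Y_1$ splits $T\tX|_D$ as
$TD\oplus\nu$, where $\nu$ is the normal bundle, on which $Y_1$ acts by $\xi$.
According to (\ref{table}), we have along $D$
\[ V^0\subset U_{-1},\qquad V^1=(V^1\cap U_{-1})\oplus(V^1\cap U_0). \]
As $\theta$ commutes with $Y_1$, it is the direct sum of two maps of line
bundles:
\[ \alpha:TD\otimes V^0\to V^1\cap U_{-1},\qquad
\beta:\nu\otimes V^0\to V^1\cap U_0. \]
The map $\alpha$ is an isomorphism, by Lemma \ref{ranktwo} for $w=(-1,0,1)$.
The version of that lemma for $D'$ shows that $\beta$ is nonzero at $x_0$,
because $\nu_{x_0}=T_{x_0}D'$.

Let us compare the degrees of the source and the target of $\beta$ on $C$. The
pull-back of $\overline E$ to $S$ is $E_1+E_2+E_3$, whose self-intersection is
$-3$. Hence $\overline E^2=-1/2$. The pull-back of $\overline E$ to $M_0$ is
$n$ times a disjoint union of smooth curves, one of which is $C$. The
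projection formula gives $nC^2=N\overline E^2$, that is,
\[ \deg\nu=-\frac N{2n}. \]
On the other hand, Lemma \ref{ranktwo} for $w=(-1,0,1)$ and for $w=(0,-1,1)$
gives
\[ \deg V^0=\frac{N(\ell-1)}{2n},\qquad
\deg(V^1\cap U_0)=\frac{N(\ell-2)}{2n}. \]
So $\beta$ is a nonzero holomorphic map between line bundles of the same
degree on a compact connected curve, and it is an isomorphism.

This proves the claim along $D$, and the same argument proves it along $D'$.
By equivariance it holds over all of $\overline E\cup\overline F$.

The determinant of $\theta:T\tX\otimes V^0\to V^1$ descends to a holomorphic
section of a line bundle on $M_0$, which is not identically zero. If it had a
zero, its zero set would be a compact curve contained in the preimage of
$T/W$. This preimage is finite over the affine variety $T/W$, so it contains
no compact curve.
\end{proof}

For a real tangent vector $\eta$ we write $\theta_\eta$ for the value of
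$\theta$ on $\eta$. By Proposition \ref{KS}, the operator norm
\begin{equation}\label{metric}
|\eta|=\bigl\|\theta_\eta:V^0\to V^1\bigr\|
\end{equation}
defines a Riemannian metric on $\tX$. It is $\Gamma$-invariant, and hence
complete. The self-duality of Proposition \ref{vhs} identifies $V^j$ with
$(V^{3-j})^*$, and $\theta_\eta$ with the negative of its transpose. It
follows that we also have
\begin{equation}\label{dual}
\bigl\|\theta_\eta:V^2\to V^3\bigr\|=|\eta|.
\end{equation}

\subsection{Growth of flat vectors}\label{growth}
In this section the infinitesimal information obtained above is turned into a
global estimate. We denote by ${\rm dist}$ the distance associated with the
metric (\ref{metric}).

\begin{proposition}\label{cosh}
Let $x,y\in\tX$, and let $\Omega_x\in V^0(x)$ and $\Omega_y\in V^0(y)$ be unit
vectors. Then
\[ |Q(\Omega_x,\Omega_y)|\geq\cosh{\rm dist}(x,y). \]
\end{proposition}
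\begin{proof}
Fix $y$, and view $v=\Omega_y$ as a flat section. Let $v=v_0+v_1+v_2+v_3$ be
its Hodge decomposition at a variable point $x$, and consider the smooth
function
\[ f=|v_0|^2-|v_3|^2. \]
Since $|v_0(x)|=|Q(\Omega_x,\Omega_y)|$, it is enough to prove that
$f(x)\geq\cosh^2{\rm dist}(x,y)$. The equality $Q(v,v)=1$ reads
\begin{equation}\label{fminus}
f-1=|v_1|^2-|v_2|^2.
\end{equation}
We need the following lemma, which is proved below.

\begin{lemma}\label{gradient}
The function $f$ has a non-degenerate local minimum at $y$, with value $1$.
Wherever $f\geq1$, we have
\[ |\grad f|\geq2\sqrt{f(f-1)}. \]
\end{lemma}

On the open set $\{f>1\}$ define $u>0$ by $f=\cosh^2u$. The lemma says that
$|\grad u|\geq1$. The vector field $\grad u/|\grad u|^2$ has length at most
one, and $u$ increases with unit speed along its flow $\Phi_s$. Because the
metric is complete, a forward trajectory stays in a compact subset of
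$\{f>1\}$ during any bounded time interval. Thus $\Phi_s$ is defined for all
$s\geq0$.

By the Morse lemma, for small $\delta>0$ the component $K_\delta$ of
$\{f\leq\cosh^2\delta\}$ containing $y$ is a small closed ball. Its boundary
$\Sigma$ lies in $\{u=\delta\}$, and the flow crosses it outwards. Set
\[ \mathcal U=K_\delta\cup\bigcup_{s\geq0}\Phi_s(\Sigma). \]
The set $\mathcal U$ is open, since the flow is transverse to $\Sigma$. For
every $L\geq\delta$, the intersection
\[ \mathcal U\cap\{f\leq\cosh^2L\}
=K_\delta\cup\bigcup_{0\leq s\leq L-\delta}\Phi_s(\Sigma) \]
is compact. As $f$ is continuous, this implies that $\mathcal U$ is closed.
Therefore $\mathcal U=\tX$.

Let $x\neq y$. For small $\delta$ the point $x$ lies outside $K_\delta$. So
$f(x)>1$, and $x$ is joined to $\Sigma$ by a trajectory of length at most
$u(x)-\delta$. Letting $\delta$ tend to zero, we obtain
${\rm dist}(x,y)\leq u(x)$, which is the required inequality.
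\end{proof}

\begin{proof}[Proof of Lemma \ref{gradient}]
The flatness of $v$ means that
\begin{equation}\label{flat}
\nabla_\eta v_j=-\theta_\eta v_{j-1}-\theta_\eta^*v_{j+1}.
\end{equation}
At $y$ we have $v_1=v_2=v_3=0$, so that $|\nabla_\eta v_1|=|\eta|$ and
$\nabla_\eta v_2=0$ there. By (\ref{fminus}),
\[ f(x)=1+{\rm dist}(x,y)^2+O\bigl({\rm dist}(x,y)^3\bigr) \]
near $y$. This proves the first assertion.

At an arbitrary point, (\ref{flat}) gives
\[ df(\eta)=-2\,{\rm Re}\,\langle v_1,\theta_\eta v_0\rangle
+2\,{\rm Re}\,\langle\theta_\eta v_2,v_3\rangle. \]
When $\eta$ runs over the unit sphere, $\theta_\eta v_0$ runs over the whole
sphere of radius $|v_0|$ in $V^1$, by Proposition \ref{KS}. We can thus choose
a unit vector $\eta$ for which the first term equals $2|v_0||v_1|$. By
(\ref{dual}), the second term has absolute value at most $2|v_2||v_3|$. Hence
\[ |\grad f|\geq2\bigl(|v_0||v_1|-|v_2||v_3|\bigr). \]
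If $f\geq1$, then $|v_0|\geq|v_3|$ and $|v_1|\geq|v_2|$, so the right hand
side is non-negative. To conclude, we use (\ref{fminus}) to write
\[ \bigl(|v_0||v_1|-|v_2||v_3|\bigr)^2
=f(f-1)+\bigl(|v_0||v_2|-|v_1||v_3|\bigr)^2. \qedhere \]
\end{proof}

\subsection{Proofs of Theorems \ref{pres} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{pres}]
We already know that $\rho$ factors through $\Gamma$, takes values in
$GL(6,\Z[\xi])$, and preserves the form $Q$ of signature $(3,3)$. Let
$y\in\tX$, and let $\|\cdot\|_y$ be the operator norm associated with the
Hodge metric at $y$. For $\gamma\in\Gamma$, the vector $\rho(\gamma)\Omega_y$
is a unit vector of $V^0(\gamma y)$. Proposition \ref{cosh} gives
\begin{equation}\label{final}
\|\rho(\gamma)\|_y\ \geq\ |Q(\rho(\gamma)\Omega_y,\Omega_y)|
\ \geq\ \cosh{\rm dist}(\gamma y,y).
\end{equation}
If $\rho(\gamma)=1$, then $\gamma$ fixes every point $y$, and so $\gamma=1$.
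Thus $\rho(B)\cong\Gamma$, and the presentation is that of (\ref{pi1}).

The action of $\Gamma$ on $\tX$ is proper and cocompact. For fixed $y$, the
distance ${\rm dist}(\gamma y,y)$ is therefore comparable with the word length
of $\gamma$. By (\ref{final}), $\log\|\rho(\gamma)\|_y$ grows linearly with
the word length. This means that $\rho$ is a quasi-isometric embedding, and in
particular that its image is discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The denominator of $\kappa-\frac1m$ equals $m$ if and only if $\ell=\kappa m$
is an integer and $\ell-1$ is prime to $m$. Let us make this explicit.
\begin{enumerate}
\item For $p=3$ it means that $m=6\ell$, with $\ell-1$ prime to $6$.
\item For $p=4$ it means that $m=4\ell$, with $\ell$ even.
\item For $p=5$ it means that $m=10j$, with $3j-1$ prime to $10$.
\end{enumerate}
These are the congruences of the statement. In these cases $k=\ell-1$, so the
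condition $k\geq2$ gives $\ell\geq3$. The group $\pi_1(M)$ has finite index in
$\pi_1^{\rm orb}X(p;m,m)$, and Theorem \ref{pres} applies. Restriction of
scalars embeds $GL(6,\Z[\xi])$ into a general linear group over $\Z$, which is
residually finite.
\end{proof}

\begin{remark}
To distinguish these surfaces we compute their Chern numbers. Let $A=-K_S$, so
that $A^2=6$. Both the hexagon and the sum of the three mirrors have class
$A$. Hence the orbifold canonical class of $X$ pulls back to
$(2\kappa-\frac1n)A$ on $S$. Summing over the strata of $S$, and using
$6/|G_p|=(1-3\kappa)^2$, we find that six times the orbifold Euler
characteristic of $X$ is
\[ 2-3(1-2\kappa)-\frac6n+\frac6{n^2}+\frac{6(1-2\kappa)}n+(1-3\kappa)^2
=\frac{9\ell^2-12\ell+6}{n^2}. \]
Every smooth finite cover of $X$ therefore satisfies
\[ \frac{c_1^2}{c_2}=3-\frac{(\ell-2)^2}{3\ell^2-4\ell+2}. \]
For $\ell\geq3$ this ratio is less than $3$ and strictly decreasing in $\ell$.
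So none of these surfaces is a ball quotient, and two of them with different
values of $\ell$ have no common finite cover.
\end{remark}

\begin{remark}\label{limit}
In any principal series representation, $Z_1$ and $Z_3$ have the same
eigenvalues. When they are semisimple, $Y_1$ and $Y_3$ thus have the same
projective order. This is why our construction is confined to the orbifolds
$X(p;m,n)$ with $m=n$. We do not know whether the remaining Mostow--Siu groups
are linear or residually finite.
\end{remark}

\end{document}
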